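\documentclass[12pt,leqno]{amsart}
\usepackage{amsthm,amssymb,amscd}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\mdim}{\mathrm{mdim}}
\newcommand{\ord}{\mathrm{ord}}
\newcommand{\ocap}{\mathrm{ocap}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\supp}{\mathrm{supp}}
\newcommand{\diff}{\mathrm{diff}}
\newcommand{\wall}{\mathrm{wall}}
\newcommand{\Av}{\mathbf{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\Rel}{\mathcal{R}}

\begin{document}

\title[Embedding aperiodic actions into Hilbert cubes]{Embedding aperiodic actions of elementary amenable groups into Hilbert cubes}
\author{Claude}
\date{Autonomous unpublished manuscript}

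\begin{abstract}
We consider actions of a countable group $G$ on compact metric spaces, and ask which of them embed into the shift on $([0,1]^N)^G$. For groups other than $\mathbb{Z}$, the known optimal results need Rokhlin towers, finite dimensionality or distality. We remove these assumptions for all elementary amenable groups, and more generally for all subexponentially amenable groups: every action without finite orbits whose dynamical dimension is less than $N/2$ embeds, and a generic orbit map is an embedding. The constant $1/2$ cannot be improved. The proof combines an auction algorithm, which yields dynamical comparison on arbitrary compact spaces, with a one-sided coding that replaces markers.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Embedding into Hilbert cubes}

Let $G$ be a countable group. A \textbf{$G$-system} is a nonempty compact metric space $(X,d)$ on which $G$ acts by homeomorphisms. It is \textbf{aperiodic} if every orbit is infinite. Free actions of infinite groups are aperiodic, and so are infinite minimal systems.

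The group acts on the Hilbert cube $([0,1]^N)^G$ by the shift $(h\omega)_g=\omega_{gh}$. The equivariant continuous maps from $X$ to this shift are exactly the \textbf{orbit maps}
\[ I_f(x)=\bigl(f(gx)\bigr)_{g\in G},\qquad f\in C(X,[0,1]^N). \]

\begin{problem}[Embedding Problem]
For which $G$-systems $X$ is there an $f\in C(X,[0,1]^N)$ such that $I_f$ is injective?
\end{problem}

For $G=\mathbb{Z}$, Jaworski \cite{Jaw} showed that $N=1$ suffices for finite dimensional aperiodic systems. In infinite dimensions, Lindenstrauss and Weiss \cite{LW} found that mean dimension is an obstruction. Lindenstrauss \cite{Lin} proved a converse for minimal systems, and its optimal form is the following.

\begin{theorem}[Gutman--Tsukamoto \cite{GT}]\label{thm: GT}
A minimal $\mathbb{Z}$-system of mean dimension less than $N/2$ embeds into the shift on $([0,1]^N)^{\mathbb{Z}}$.
\end{theorem}

The paper \cite{GT} singles out two questions: what happens for general systems, and what happens for non-commutative groups?

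Work on the second question has relied on tilings of the orbits. Gutman, Qiao and Tsukamoto \cite{GQT} treated $\mathbb{Z}^k$-actions with the marker property. Naryshkin \cite{Nar24} treated free actions of amenable groups with the uniform Rokhlin property and comparison, and Gutman and Liu \cite{GuL} showed that embeddings are generic in that setting. These hypotheses are real restrictions, since there are free $\mathbb{Z}$-actions without the marker property \cite{TTY,Shi23}. For finite dimensional spaces no tilings are needed \cite{GLM}.

The first question had an unexpected answer. Dranishnikov and Levin \cite{DL} constructed a free $\mathbb{Z}$-action of mean dimension zero which embeds into no such shift. Meyerovitch \cite{Mey} then introduced a finer invariant, the \textit{dynamical dimension} $\dim(X,G)$, which we review in Section \ref{subsec: dimension}. It is at most $N$ for every subsystem of $([0,1]^N)^G$, and it equals the mean dimension in the presence of the uniform Rokhlin property. He proved that $\dim(X,G)<N/2$ gives an embedding in a measure-theoretic sense, and a true embedding for distal systems. For the integers the picture is now complete.

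\begin{theorem}[Shi \cite{Shi26}]
A $\mathbb{Z}$-system with $\dim(X,\mathbb{Z})<N/2$ embeds into the shift on $([0,1]^N)^{\mathbb{Z}}$.
\end{theorem}

Shi's proof uses banded matrices and the linear order of $\mathbb{Z}$.

We address both questions at once. The \textbf{subexponentially amenable} groups form the smallest class of countable groups which contains the finitely generated groups of subexponential growth and is closed under subgroups, quotients, extensions and increasing unions. This class contains all countable elementary amenable groups. In particular it contains all countable solvable groups and all countable locally finite groups.

\begin{theorem}[Main Theorem]\label{thm: main}
Let $G$ be a subexponentially amenable group, and let $X$ be an aperiodic $G$-system with
\[ \dim(X,G)<\frac{N}{2}. \]
Then $I_f$ is an embedding for a dense $G_\delta$ set of $f\in C(X,[0,1]^N)$.
\end{theorem}

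We assume no freeness, minimality or marker property. Already for $G=\mathbb{Z}$ the hypothesis cannot be weakened to $\dim(X,G)\le N/2$. Indeed, the minimal system of \cite{LT} has mean dimension $N/2$, hence dynamical dimension $N/2$, and it does not embed.

The properties of dynamical dimension proved in \cite[Proposition 3.1, Theorems 5.1, 8.1 and 9.2]{Mey} give the following consequences.

\begin{corollary}
Let $G$ be subexponentially amenable, and let $X$ be an aperiodic $G$-system.

\noindent
(1) $X$ embeds into $([0,1]^N)^G$ for some $N$ if and only if $\dim(X,G)<\infty$.

\noindent
(2) If $X$ has the small boundary property, then it embeds into $[0,1]^G$.

\noindent
(3) If the action is free, has the uniform Rokhlin property and satisfies $\mdim(X,G)<N/2$, then $X$ embeds into $([0,1]^N)^G$.
\end{corollary}

Statement (3) recovers Theorem \ref{thm: GT} and the theorem of \cite{GQT}. For these groups it also removes the comparison hypothesis from \cite{Nar24,GuL}.

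\subsection{Embedding via comparison}\label{subsec: comparison intro}

Our strategy is to encode most of each orbit by a generic signal, and to send the remaining information to places where the signal has room for it:
\[
\begin{CD}
\text{Ambiguous sites} @>{\text{comparison}}>> \text{Switches} @>{\text{one-sided coding}}>> \text{Signal}.
\end{CD}
\]
The first arrow rests on a result of independent interest.

Write $[n]=\{1,\dots,n\}$ and $X^{[n]}=X\times[n]$. The sets $X\times\{i\}$ are the \textbf{sheets}. Let $\M(X)$ be the set of invariant Borel probability measures on $X$. We extend each $\mu\in\M(X)$ to $X^{[n]}$ by summing over the sheets.

An \textbf{arrow} $\gamma=(g,i,j)$ is the homeomorphism $(x,i)\mapsto(gx,j)$ between two sheets, and $g$ is its \textbf{group part}. For $A\subset X^{[m]}$ and $B\subset X^{[n]}$ we write $A\prec B$ if $A$ is covered by finitely many open sets $Q_\alpha$ for which there are arrows $\gamma_\alpha$ such that the sets $\gamma_\alpha Q_\alpha$ are pairwise disjoint subsets of $B$. It is understood that $Q_\alpha$ lies in the source sheet of $\gamma_\alpha$. This is the subequivalence relation of Kerr \cite{Ker}.

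\begin{theorem}\label{thm: comparison}
Let $X$ be a $G$-system, let $A\subset X^{[m]}$ be compact and let $B\subset X^{[n]}$ be open.

\noindent
(1) If $G$ is subexponentially amenable and $3\mu(A)<\mu(B)$ for all $\mu\in\M(X)$, then $A\prec B$.

\noindent
(2) If all finitely generated subgroups of $G$ have subexponential growth and $\mu(A)<\mu(B)$ for all $\mu\in\M(X)$, then $A\prec B$.
\end{theorem}

Nothing is assumed about the space or the action. For zero dimensional $X$, statement (2) is due to Downarowicz and Zhang \cite{DZ}, and Glasner and Liu \cite{GlL} extended it to all amenable groups. On arbitrary compact spaces, Naryshkin \cite{Nar22} proved comparison for minimal actions of groups of polynomial growth.

\subsection{Open problems}

Our results leave three questions open.

\begin{itemize}
\item \textit{Does Theorem \ref{thm: main} hold for all amenable groups?} Subexponential amenability is used only in Theorem \ref{thm: comparison}. By Theorem \ref{thm: technical} below, it would be enough to prove Theorem \ref{thm: comparison} (1) for all amenable groups, with any constant in place of $3$.

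\item \textit{Can one allow finite orbits?} This is possible for $G=\mathbb{Z}$ by \cite{Shi26}. Our proof needs sets of small diameter to have small invariant measure.

\item \textit{Is $\dim(X,G)=\mdim(X,G)$ for free minimal actions of amenable groups?} A positive answer would let us state Theorem \ref{thm: main} for such actions in terms of mean dimension.
\end{itemize}

\section{Basic materials}

From now on $G$ is a countable amenable group and $X$ is a $G$-system.

\subsection{Review of averaging}

Fix a two-sided F{\o}lner sequence of $G$. A finite set is called \textit{sufficiently invariant} if it is a late enough term of this sequence. For a finite set $F\subset G$, a function $u$ on $X$ and a set $E\subset X^{[n]}$, put
\[ \Av_Fu(x)=\frac{1}{|F|}\sum_{g\in F}u(gx),\qquad |E|_{F,x}=\#\{(g,i)\in F\times[n] \mid (gx,i)\in E\}. \]
For Borel sets we put $\ocap(E)=\sup_{\mu\in\M(X)}\mu(E)$. We say that $E$ is \textbf{$F$-syndetic} if $|E|_{F,x}\ge1$ for all $x$, and \textbf{syndetic} if this holds for some finite $F$. An $F$-syndetic Borel set satisfies $\mu(E)\ge 1/|F|$ for all $\mu\in\M(X)$. We also write
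\[ \langle t\rangle=\min(1,\max(0,t)). \]

\begin{lemma}\label{lem: averaging}
(1) If bounded upper semicontinuous functions $u_k$ decrease to a bounded function $u$, then $\sup_\mu\int u_k\,d\mu\to\sup_\mu\int u\,d\mu$. In particular, a compact set has compact neighborhoods of almost the same $\ocap$.

\noindent
(2) If $u$ is bounded and upper semicontinuous and $\int u\,d\mu<c$ for all $\mu\in\M(X)$, then $\Av_Fu<c$ everywhere for sufficiently invariant $F$.

\noindent
(3) If an open set has positive measure for all $\mu\in\M(X)$, then it contains a compact syndetic set.

\noindent
(4) If $X$ is aperiodic and $\delta>0$, then every closed subset of $X$ of sufficiently small diameter has $\ocap<\delta$.
\end{lemma}

\begin{proof}
(1) The sets $\{\mu\mid\int u_k\,d\mu\ge c\}$ are compact and nested.

(2) Otherwise a weak$^*$ limit of measures $|F|^{-1}\sum_{g\in F}\delta_{gx}$ is an invariant measure with $\int u\,d\mu\ge c$.

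(3) Every orbit closure carries an invariant measure, so every orbit meets the projection of the open set to $X$. Finitely many translates of this projection cover $X$, and we shrink this cover to a compact one.

(4) For any $k$, each point has a closed neighborhood with $k$ pairwise disjoint translates. Such a neighborhood has $\ocap\le1/k$. Take a Lebesgue number of the resulting cover.
\end{proof}

\subsection{Review of dynamical dimension}\label{subsec: dimension}

For a finite open cover $\mathcal{V}$ of $X$, put $\ord(\mathcal{V},x)=\#\{V\in\mathcal{V}\mid x\in V\}-1$. Following \cite{Mey}, we define
\[ \dim(X,G)=\sup_{\mathcal{U}}\ \inf_{\mathcal{V}}\ \sup_{\mu\in\M(X)}\int_X\ord(\mathcal{V},x)\,d\mu(x). \]
Here $\mathcal{U}$ runs over the finite open covers of $X$, and $\mathcal{V}$ runs over their finite open refinements.

We use this definition only through the next lemma. It is a form of the Ostrand--Kolmogorov covers of \cite[Section 2]{Mey}.

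\begin{lemma}\label{lem: cells}
Let $\dim(X,G)<\rho$, $k\ge1$ and $\varepsilon>0$. There are continuous functions $e_1,\dots,e_k:X\to[0,1]$ with
\[ \sup_{\mu\in\M(X)}\int(e_1+\dots+e_k)\,d\mu<\rho \]
such that, for each $i$, the closure of $\{e_i<1\}$ is a disjoint union of finitely many compact sets of diameter less than $\varepsilon$. We call these sets the \textbf{cells} of $e_i$.
\end{lemma}

\begin{proof}
Take an open cover $\mathcal{V}=\{V_1,\dots,V_r\}$ of mesh less than $\varepsilon$ with $\sup_\mu\int\ord(\mathcal{V},x)\,d\mu<\rho$. Take a subordinate partition of unity $(\phi_j)$, and put $s_j=\phi_1+\dots+\phi_j$ and $s_0=0$. Choose distinct numbers $t_1,\dots,t_k\in(0,1)$.

For fixed $i$, the open sets $\{s_{j-1}<t_i<s_j\}\subset V_j$ are pairwise disjoint. The complement of their union is the closed set $Z_i$ of points at which some $s_j$ equals $t_i$. The numbers $s_j(x)$ take at most $\ord(\mathcal{V},x)$ values in $(0,1)$. Hence $\sum_i1_{Z_i}\le\ord(\mathcal{V},\cdot)$.

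By Lemma \ref{lem: averaging} (1), we can choose $e_i$ equal to $1$ near $Z_i$ and satisfying the integral bound. The cells are the intersections of the closure of $\{e_i<1\}$ with the above open sets.
\end{proof}

By the Tietze theorem, a continuous function can be made constant on each cell by a perturbation which is small when the cells are small. The constants can be varied independently in open intervals.

\section{Technical main theorem and the proof of Theorem \ref{thm: main}}

\subsection{Technical main theorem}

We say that $X$ has \textbf{weak comparison} if there is a constant $C$ with the following property. Whenever $A\subset X^{[m]}$ is compact, $B\subset X^{[n]}$ is open and $C\mu(A)<\mu(B)$ for all $\mu\in\M(X)$, we have $A\prec B$.

\begin{theorem}\label{thm: technical}
Let $G$ be any countable amenable group. Let $X$ be an aperiodic $G$-system with weak comparison and $\dim(X,G)<N/2$. Then $I_f$ is an embedding for a dense $G_\delta$ set of $f\in C(X,[0,1]^N)$.
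\end{theorem}

\subsection{Proof of Theorem \ref{thm: main}}

By Theorem \ref{thm: comparison} (1), every action of a subexponentially amenable group has weak comparison with $C=3$. So Theorem \ref{thm: main} follows from Theorem \ref{thm: technical}. We prove Theorem \ref{thm: comparison} in Section \ref{sec: auction} and Theorem \ref{thm: technical} in Section \ref{sec: final}.

\subsection{Ideas of the proof}

This subsection is informal and is not used later.

Consider first a toy model. Suppose that we have an orbit map for which the \textit{ambiguous} points, those lying in a fiber of diameter at least $\varepsilon$, form a set $A$ of very small measure. Suppose also that two spare coordinates are given to us.

A point of $A$ is determined up to $\varepsilon$ by $m$ real numbers. Comparison gives $A\times[m]\prec X$, so each of these numbers can be sent to a private place in the orbit. There one spare coordinate records who the sender is, and the other records the number. This repairs the map. The use of comparison to relocate a small remainder is due to Naryshkin \cite{Nar24}, and it descends from the ``tax system'' of \cite{GT}.

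Four difficulties separate this model from the theorem.

\begin{itemize}
\item \textbf{Difficulty 1.} On a connected space, a matching cannot vary continuously without occupying several targets at once. We use an auction in which the bids are gradually withdrawn. Every finite stage is continuous, while the discontinuous limit wastes no target at all. We count in the limit and stop at a finite stage (Section \ref{sec: auction}).

\item \textbf{Difficulty 2.} There are no spare coordinates. We would like to sacrifice a sparse set of coordinates, but without the marker property such an open syndetic set need not exist. We use a syndetic set which is sparse \textit{except near a wall} $\{h=0\}$. A point lying on the wall has lost a parameter, and this pays for the sacrificed coordinate (Section \ref{sec: markers}).

\item \textbf{Difficulty 3.} The wall must be so thin that the receiver cannot tell which coordinates were sacrificed. So we use \textit{switches}. On a coarse cell the ordinary signal stays above a fixed floor. A value below the floor certifies that a second coordinate carries a message (Sections \ref{sec: markers} and \ref{sec: final}).

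\item \textbf{Difficulty 4.} The receiver must recognize the coarse cell. For this, the fiber of a typical point must not contain even an atypical point, which is more than the almost embedding theorem of \cite{Mey} gives. We make atypical points reveal themselves by shifting their signal (Section \ref{sec: decoding}).
\end{itemize}

\section{Auction and comparison}\label{sec: auction}

Here we prove Theorem \ref{thm: comparison}. Finite groups are allowed in this section.

\subsection{Expanding pairs}

For $E\subset X^{[n]}$ and $x\in X$, put $E_x=\{(g,i)\mid(gx,i)\in E\}\subset G\times[n]$. Let $A\subset X^{[m]}$ and $B\subset X^{[n]}$, let $D\subset G$ be finite and let $\kappa>0$. For $U\subset G\times[m]$, put
\[ DU=\{(sg,j)\mid s\in D,\ (g,i)\in U,\ j\in[n]\}. \]
We say that $(A,B)$ is \textbf{$(\kappa,D)$-expanding} if
\[ |DU\cap B_x|\ge\kappa|U|\qquad\text{for all $x\in X$ and all finite $U\subset A_x$.} \]
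It is \textbf{$\kappa$-expanding} if this holds for some $D$. We may always enlarge $D$ so that it is symmetric and contains the identity.

If $(A,B)$ is $(\kappa,D)$-expanding and $(B,B_1)$ is $(\kappa_1,D_1)$-expanding, then $(A,B_1)$ is $(\kappa\kappa_1,D_1D)$-expanding.

\begin{lemma}\label{lem: expanding}
(1) If $A$ and $B$ are Borel and $(A,B)$ is $\kappa$-expanding, then $\kappa\mu(A)\le\mu(B)$ for all $\mu\in\M(X)$.

\noindent
(2) If $A$ is compact, $B$ is open and $\kappa\mu(A)<\mu(B)$ for all $\mu\in\M(X)$, then $(A,B)$ is $\kappa$-expanding.

\noindent
(3) Let $A$ be compact, $B$ open, $(A,B)$ be $(\kappa,D)$-expanding, and $0<\kappa'<\kappa$. Then there are a compact neighborhood $A'$ of $A$, a compact set $B'\subset B$, and continuous functions $w_\gamma\ge0$ on $X^{[m]}$, indexed by the arrows with group part in $D$, such that $w_\gamma$ vanishes outside $\gamma^{-1}B'$ and
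\begin{equation}\label{eq: weights}
\sum_\gamma w_\gamma\ge1\ \text{ on }A',\qquad \sum_\gamma w_\gamma(\gamma^{-1}t)\le\frac1{\kappa'}\quad(t\in X^{[n]}).
\end{equation}
The second sum runs over the arrows ending in the sheet of $t$. In particular $(A',B')$ is $(\kappa',D)$-expanding.
\end{lemma}

\begin{proof}
(1) We have $\kappa|A|_{F,x}\le|B|_{DF,x}$. Integrate, and let $F$ run along the F{\o}lner sequence.

(2) Lemma \ref{lem: averaging} (2) gives $F$ with $\kappa|A|_{F,x}\le|B|_{F,x}$ for all $x$. Put $D=FF^{-1}$, and let $U\subset A_x$ be finite. If $U$ meets $Fh\times[m]$, then $Fh\times[n]\subset DU$. So for every $h\in G$,
\[ \kappa\,|U\cap(Fh\times[m])|\le|DU\cap B_x\cap(Fh\times[n])|. \]
Sum over $h$ and divide by $|F|$.

(3) Take $\kappa'<\kappa''<\kappa$ and a finite set $T\neq\emptyset$ with $|DT|\le(\kappa/\kappa'')|T|$. Let $x\in X$. By the fractional form of Hall's theorem, there are weights $\nu_x(u,t)\ge0$, supported on the pairs $u\in A_x\cap(T\times[m])$ and $t\in D\{u\}\cap B_x$, with total weight $1$ at each such $u$ and at most $1/\kappa$ at each $t$.

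Since $A$ is closed and $B$ is open, $x$ has a neighborhood all of whose points $y$ satisfy
\[ A_y\cap(T\times[m])\subset A_x,\qquad B_x\cap(DT\times[n])\subset B_y. \]
Take a finite partition of unity $(\phi_\alpha)$ with supports in such neighborhoods of points $x_\alpha$. For $\gamma=(s,i,j)$ put
\[ w_\gamma(z,i)=\frac{\kappa''}{\kappa'}\cdot\frac1{|T|}\sum_{g\in T}\sum_\alpha\phi_\alpha(g^{-1}z)\,\nu_{x_\alpha}\bigl((g,i),(sg,j)\bigr), \]
and put $w_\gamma=0$ on the other sheets. Then $\sum_\gamma w_\gamma=\kappa''/\kappa'>1$ on $A$, and $\gamma(\supp\,w_\gamma)\subset B$. Grouping the terms according to $sg\in DT$, we see that the second sum in (\ref{eq: weights}) is at most
\[ \frac{\kappa''}{\kappa'}\cdot\frac{|DT|}{\kappa|T|}\le\frac1{\kappa'}. \]
Put $A'=\{\sum w_\gamma\ge1\}$ and $B'=\bigcup_\gamma\gamma(\supp\,w_\gamma)$. The last assertion follows by counting the total weight leaving $U$.
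\end{proof}

\subsection{The auction}

The next lemma is a continuous version of the auction algorithm for matchings \cite{Ber}. It plays the role which maximal clopen matchings play in \cite{DZ,GlL}. The points of $X^{[m]}$ bid for the points of $X^{[n]}$ in a fixed periodic order, and a later bid beats an earlier one. At first everybody bids until the end. Then each bidder stops earlier whenever it can do so and still win a target.

\begin{lemma}\label{lem: auction}
Let $A\subset X^{[m]}$ be compact with a compact neighborhood $A'$. Let $B'\subset B\subset X^{[n]}$ with $B'$ compact and $B$ open. Suppose that $(A',B')$ is $(\kappa,D)$-expanding, where $D$ is symmetric. For each $k\ge1$ there are compact sets $A\supset R_1\supset R_2\supset\cdots$ with the following properties.

\noindent
(1) For each $l$, we have $A\setminus R_l\prec B$. The witnessing open sets lie in $A'$, and the arrows have group part in $D$.

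\noindent
(2) For $R=\bigcap_lR_l$, the pair $(R,A')$ is $(\kappa^k,D^{2k})$-expanding.
\end{lemma}

\begin{proof}
Let $p=mn|D|$ be the number of arrows with group part in $D$, and put $M=(k+1)p$. List these arrows periodically as $\gamma_1,\dots,\gamma_M$. Take continuous functions $\chi:X^{[m]}\to[0,1]$ and $\beta:X^{[n]}\to[0,1]$ with
\[ \chi|_A=1,\quad\supp\,\chi\subset A',\qquad\beta|_{B'}=1,\quad\supp\,\beta\subset B. \]

Let $a:X^{[m]}\to[0,\infty)$ be any function. We think of $a(v)$ as the time at which $v$ stops bidding. For $t$ in the target sheet of $\gamma_r$, define a penalty
\[ \pi_r[a](t)=1-\beta(t)+4\sum_{r'>r}\Bigl(a(\gamma_{r'}^{-1}t)-r'+\frac14\Bigr)^+, \]
where $r'\le M$ runs over the indices for which $\gamma_{r'}$ ends in the sheet of $t$. Put
\[ (\Theta a)(v)=\min\Bigl((M+1)\chi(v),\ \min_r\bigl\{r+\tfrac12+(M+1)\pi_r[a](\gamma_rv)\bigr\}\Bigr), \]
where $r$ runs over the indices for which $\gamma_r$ starts in the sheet of $v$.

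The operator $\Theta$ is monotone and preserves continuity. Put $a_0=(M+1)\chi$ and $a_l=\Theta a_{l-1}$. These functions are continuous and decrease pointwise to a function $a$. Since $(\Theta a)(v)$ depends continuously on finitely many values of $a$, we have $\Theta a=a$. Define
\[ R_l=\{v\in A\mid a_l(v)=M+1\}. \]

(1) Fix $l\ge1$. For each $r$ consider the open set
\[ H_r=\{v\mid a_l(v)>r,\ \pi_r[a_l](\gamma_rv)<1\}\subset A' \]
in the source sheet of $\gamma_r$. If $v\in A\setminus R_l$, then
\[ M+1>a_l(v)=r+\tfrac12+(M+1)\pi_r[a_{l-1}](\gamma_rv) \]
for some $r$. As $\pi_r[a_l]\le\pi_r[a_{l-1}]$, this gives $v\in H_r$.

If $t\in\gamma_rH_r$, then $\beta(t)>0$, and $a_l(\gamma_{r'}^{-1}t)<r'$ for all relevant $r'>r$. The first fact gives $t\in B$, and the second gives $t\notin\gamma_{r'}H_{r'}$. So the sets $\gamma_rH_r$ are pairwise disjoint subsets of $B$.

(2) Let $t\in B'$, and suppose that $a(\gamma_r^{-1}t)>r-\frac14$ for some $r$. Let $r(t)$ be the largest such index, and call $u(t)=\gamma_{r(t)}^{-1}t$ the \textit{winner} of $t$. Then $\pi_{r(t)}[a](t)=0$. So the equation $\Theta a=a$ gives
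\[ r(t)-\tfrac14<a(u(t))\le r(t)+\tfrac12. \]
Thus the number $a(u(t))$ determines $r(t)$. In other words, \textit{each point wins at most one target, by a uniquely determined arrow}.

Put $S_j=\{a\ge jp\}$. For $j\ge1$ we have $S_j\subset A'$. Let $2\le j\le k+1$, $x\in X$, and let $U\subset(S_j)_x$ be finite. Take $(h,i)\in DU\cap B'_x$ and put $t=(hx,i)$. Then $t=\gamma_rv$ for some $v\in S_j$ and some $r$ with $(j-1)p<r\le jp$. Since $a(v)\ge r$, the winner of $t$ exists and $r(t)\ge r$. Hence $u(t)\in S_{j-1}$.

Applying $\gamma_{r(t)}^{-1}$ to $(h,i)$ therefore defines a map
\[ DU\cap B'_x\longrightarrow D^2U\cap(S_{j-1})_x, \]
which is injective by the preceding paragraph. Its domain has at least $\kappa|U|$ elements. So $(S_j,S_{j-1})$ is $(\kappa,D^2)$-expanding. Since $R\subset S_{k+1}$ and $S_1\subset A'$, we get (2).
\end{proof}

\begin{corollary}\label{cor: subexp}
Suppose that all finitely generated subgroups of $G$ have subexponential growth. If $A$ is compact, $B$ is open and $(A,B)$ is $\kappa$-expanding for some $\kappa>1$, then $A\prec B$.
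\end{corollary}

\begin{proof}
By Lemma \ref{lem: expanding} (3), we can apply Lemma \ref{lem: auction} after decreasing $\kappa>1$. Choose $k$ with $\kappa^k>m|D^{2k}|$. Then $R$ is empty, so some $R_l$ is empty.
\end{proof}

\subsection{Group extensions}

We say that an amenable group $G$ has the \textbf{Hall property} if, in every $G$-system, $A\prec B$ holds whenever $A$ is compact, $B$ is open and $(A,B)$ is $3$-expanding. The trivial group has this property by Corollary \ref{cor: subexp}. The property passes to increasing unions, because a finite set $D$ lies in one member of the union.

In a group of exponential growth the auction may leave a remainder. This remainder expands exponentially, and we use the expansion to push it into few cosets of a subgroup. An induction over group extensions was used for almost finiteness by Kerr and Naryshkin \cite{KN}.

\begin{lemma}\label{lem: extension}
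Let $H$ be a subgroup of $G$ with the Hall property. Suppose that, for every finite $D\subset G$, the number of cosets $Hg$ meeting $D^k$ grows subexponentially in $k$. Then $G$ has the Hall property.
\end{lemma}

\begin{proof}
Let $A\subset X^{[m]}$ be compact, $B\subset X^{[n]}$ open, and let $(A,B)$ be $(3,D)$-expanding. We may assume that $D$ is symmetric and contains the identity. Choose $k$ so large that the number $q$ of cosets $Hg$ meeting $D^{2k+3}$ satisfies
\begin{equation}\label{eq: choice of k}
\frac{(5/4)^k}{2n|D^2|}>3q.
\end{equation}

Lemma \ref{lem: expanding} (3) gives a $(5/2,D)$-expanding pair $(A',B')$. Let $2A\subset2A'\subset X^{[2m]}$ consist of two copies of $A$ and of $A'$. Then $(2A',B')$ is $(5/4,D)$-expanding, and we apply Lemma \ref{lem: auction} to $2A$.

Let $Z_l$ and $Z$ be the sets of points of $A$ having a copy in $R_l$ and in $R$, respectively. The pair $(Z,A')$ is $(\frac12(5/4)^k,D^{2k})$-expanding. So $(Z,B)$ is $((5/4)^k,D^{2k+1})$-expanding. By Lemma \ref{lem: expanding} (3), there is a compact neighborhood $Z'$ of $Z$ such that $(Z',B)$ is $(\frac12(5/4)^k,D^{2k+1})$-expanding. Fix $l$ with $Z_l\subset\mathrm{int}\,Z'$.

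Both copies of the compact set $A_1=A\setminus\mathrm{int}\,Z'$ are covered by the open sets given by Lemma \ref{lem: auction} (1). Shrink the sets covering the first copy. We can arrange that they still cover it, that their closures lie in the original sets, and that every point of these closures has its second copy covered as well. Let $P\subset B$ be the union of the images of the closures under their arrows. Then $P$ is compact and $A_1\prec P$.

A point of $P$ is the target of the first copy of some point, and the target of the second copy lies in $B\setminus P$. Hence every point of $B$ is carried into $B\setminus P$ by an arrow with group part in $D^2$. This gives maps $B_x\to(B\setminus P)_x$ whose fibers have at most $n|D^2|$ elements. So $(B,B\setminus P)$ is $(1/(n|D^2|),D^2)$-expanding.

By (\ref{eq: choice of k}), we can apply Lemma \ref{lem: expanding} (3) to $(Z',B\setminus P)$ with the set $D^{2k+3}$ and with $\kappa'=3q$. Let $w_\gamma$ be the resulting weights, and let $Hg_1,\dots,Hg_q$ be the cosets meeting $D^{2k+3}$. Let $Y_r$ be the set of $v\in Z'$ at which the arrows with group part in $Hg_r$ have total weight at least $1/q$. The sets $Y_r$ are compact and cover $Z'$.

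Place the sets $g_rY_r$ on separate sheets, and call their union $Y\subset X^{[mq]}$. For $v\in Y_r$ and an arrow $\gamma$ with group part in $Hg_r$, send the weight $q\,w_\gamma(v)$ from $g_rv$ to $\gamma v$. Only elements of $H$ are used. Each point of $Y$ sends at least $1$, and each point of $B\setminus P$ receives at most $1/3$. So $(Y,B\setminus P)$ is $3$-expanding in the $H$-system $X$.

The Hall property of $H$ gives $Y\prec B\setminus P$, and hence $Z'\prec B\setminus P$. Together with $A_1\prec P$, this proves $A\prec B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: comparison}]
(1) Let $\mathcal{T}$ be the class of countable amenable groups $Q$ with the following property: if $H$ is a normal subgroup of a group $G$, $H$ has the Hall property, and $G/H$ is a subquotient of $Q$, then $G$ has the Hall property.

By Lemma \ref{lem: extension}, $\mathcal{T}$ contains the finitely generated groups of subexponential growth. It is closed under subgroups and quotients by definition. It is closed under extensions, because a subquotient of an extension is an extension of subquotients, so we can apply the hypothesis twice. It is closed under increasing unions, because the Hall property is.

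Thus $\mathcal{T}$ contains every subexponentially amenable group. Taking $H$ trivial, we see that these groups have the Hall property. Now use Lemma \ref{lem: expanding} (2).

(2) The function $\mu\mapsto\mu(B)-\mu(A)$ is lower semicontinuous and positive on the compact set $\M(X)$. So there is $\kappa>1$ with $\kappa\mu(A)<\mu(B)$ for all $\mu$. Apply Lemma \ref{lem: expanding} (2) and Corollary \ref{cor: subexp}.
\end{proof}

\section{Markers with walls and switches}\label{sec: markers}

The following lemma is our substitute for the marker property. It produces a syndetic open set which is sparse outside the transition region of a cutoff function. The syndeticity does not deteriorate as this region becomes thin.

\begin{lemma}\label{lem: marker}
Let $O_1,\dots,O_L\subset X^{[N]}$ be disjoint open sets, and let $K\subset\bigcup O_l$ be syndetic. Let $F_0\subset G$ be a nonempty finite set with $|O_l|_{F_0,x}\le\delta|F_0|$ for all $l$ and $x$. Then there is a finite set $F_1\subset G$ with the following property.

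For every continuous $\varpi:X^{[N]}\to[0,1]$ with $\varpi|_K=1$ and $\supp\,\varpi\subset\bigcup O_l$, there are an open set $W$ and a compact set $S$ in $X^{[N]}$ such that:

\noindent
(1) $W$ is $F_1$-syndetic.

\noindent
(2) $W\subset\{\varpi>0\}$ and $W\cap\{\varpi=1\}\subset S$.

\noindent
(3) $|S|_{F_0,x}\le\delta|F_0|$ for all $x$. In particular $\ocap(S)\le\delta$.
\end{lemma}

\begin{proof}
Take a finite symmetric set $T$ containing $F_0$ and the identity, such that $K$ is $T$-syndetic. Let $|g|$ be the word length on the subgroup generated by $T$, and put $F_1=T^{4L}$.

Define a continuous function $c$ on $X^{[N]}$ by $c=\varpi l+(1-\varpi)(L+2)$ on $O_l$, and $c=L+2$ elsewhere. Put
\[ \theta(x)=\min_{g,\,i}\Bigl(c(gx,i)+\frac{|g|}4\Bigr). \]
Since $K$ is $T$-syndetic, $\theta\le L+\frac14$. Since $c\ge1$, the minimum is attained at some $g\in F_1$. So $\theta$ is continuous. Moreover $|\theta(sx)-\theta(x)|\le\frac14$ for $s\in T$. Define
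\begin{align*}
W&=\{(x,i)\mid c(x,i)<\theta(x)+\tfrac14\},\\
S&=\{(x,i)\mid\varpi(x,i)=1,\ c(x,i)\le\theta(x)+\tfrac14\}.
\end{align*}

If $(g,i)$ attains the minimum for $x$, then $\theta(gx)\ge\theta(x)-|g|/4=c(gx,i)$. So $(gx,i)\in W$, which proves (1). On $W$ we have $c<L+2$, which gives (2).

For (3), let $s\in F_0$ and $(sx,i)\in S\cap O_l$. Then $\theta(sx)\le l\le\theta(sx)+\frac14$. So $l$ lies in $[\theta(x)-\frac14,\theta(x)+\frac12]$, and this interval contains at most one integer.
\end{proof}

Next we construct the switches. Each point of $E_j$ below will be a switch which controls one other coordinate, its \textit{register}. Several switches may share a register.

\begin{lemma}\label{lem: switches}
Let $X$ be aperiodic with $\dim(X,G)<N/2$, and let $\varepsilon_0>0$. There are disjoint open sets $O_1,\dots,O_L\subset X^{[N]}$, each lying in one sheet and of diameter less than $\varepsilon_0$, disjoint nonempty open sets $E_1,\dots,E_q\subset X^{[N]}$, and arrows $\gamma_1,\dots,\gamma_q$ such that:

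\noindent
(1) Each $E_j$ lies in one of the $O_l$, and $\gamma_jE_j\subset\bigcup O_l$.

\noindent
(2) $\bigcup_j\gamma_jE_j$ is disjoint from $\bigcup_jE_j$.

\noindent
(3) $\bigcup_jE_j$ contains a compact syndetic set.
\end{lemma}

\begin{proof}
Take $\dim(X,G)<\rho<N/2$ and put $\delta=(N-2\rho)/4$. By Lemma \ref{lem: averaging} (4), we may assume that closed sets of diameter at most $\varepsilon_0$ have $\ocap<\delta$.

Apply Lemma \ref{lem: cells} with $k=N$, and put $V=\{(x,i)\mid e_i(x)<1\}$. Then $\mu(V)>N-\rho$ for all $\mu\in\M(X)$. Let $O_1,\dots,O_L$ be disjoint small open neighborhoods of the cells, each in its own sheet.

By Lemma \ref{lem: averaging} (2) and (3), we can apply Lemma \ref{lem: marker} with $K=\overline V$ and any admissible $\varpi$. Let $W$ and $S$ be the resulting sets. Take a compact syndetic set $A\subset W$, and put $B=V\setminus S$. Then $B$ is open and disjoint from $W$. For all $\mu\in\M(X)$,
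\[ \mu(A)\le\mu(X^{[N]}\setminus V)+\mu(S)<\rho+\delta<N-\rho-\delta<\mu(B). \]

By Lemma \ref{lem: expanding} (2) and (3), we can apply Lemma \ref{lem: auction} with some $\kappa>1$ and with $A'\subset W$. Choose $k$ with $N\kappa^{-k}<\inf_\mu\mu(A)$. Lemma \ref{lem: expanding} (1) gives $\ocap(R)\le N\kappa^{-k}$. By Lemma \ref{lem: averaging} (1), we have $\ocap(R_l)<\inf_\mu\mu(A)$ for some $l$.

Consider the witnesses of $A\setminus R_l\prec B$. They are open subsets of $W$, and their images are disjoint open subsets of $B$. The union of these images has positive measure for all $\mu$. Let the $E_j$ be the nonempty intersections of these images with the sets $O_l$, and let the $\gamma_j$ be the inverses of the corresponding arrows. Then (1) and (2) hold, and (3) follows from Lemma \ref{lem: averaging} (3).
\end{proof}

\section{Decoding with erasures}\label{sec: decoding}

In this section $X$ is aperiodic. We fix numbers
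\[ \dim(X,G)<\rho<N/2,\qquad 0<\eta<N-2\rho, \]
and nonempty finite sets $\Lambda\subset\mathbb{R}$ and $F_0\subset G$.

Let $\Phi=(f,h)\in C(X^{[N]},\mathbb{R}^2)$. We regard $f$ as the signal and $\{h=0\}$ as the wall. For $w\ge0$ and $x,y\in X$, let $\diff_w(x,y)$ be the number of $i\in[N]$ with
\begin{equation}\label{eq: discrepancy}
|f(x,i)-f(y,i)|>w,\quad\dist(f(x,i),\Lambda)>w,\quad\dist(f(y,i),\Lambda)>w.
\end{equation}
Let $\wall_w(x)$ be the number of $i\in[N]$ with $|h(x,i)|\le w$. Put
\[ \sigma_w(x,y)=\diff_w(x,y)-\wall_w(x)-\wall_w(y). \]
Using the diagonal action on $X\times X$, we define
\[ \Rel_w(\Phi)=\{(x,y)\mid\Av_{F_0}\sigma_w(gx,gy)\le\eta\ \text{ for all }g\in G\}. \]
These are the pairs which could be confused if we erased one coordinate for each visit to the wall, and a further set of coordinates of density $\eta$.

The relation $\Rel_w(\Phi)$ is symmetric and invariant. The function $\sigma_w(x,y)$ is lower semicontinuous in $(x,y,\Phi,w)$. So the condition $(x,y)\in\Rel_w(\Phi)$ is closed in $(x,y,\Phi,w)$. In particular the set
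\[ A_\varepsilon(\Phi)=\{x\mid\exists y:\ (x,y)\in\Rel_0(\Phi),\ d(x,y)\ge\varepsilon\} \]
is compact. The next result strengthens the almost embedding theorem of \cite{Mey} in the aperiodic amenable case.

\begin{proposition}\label{prop: decoding}
For a dense set of $\Phi\in C(X^{[N]},\mathbb{R}^2)$, we have $\ocap(A_\varepsilon(\Phi))=0$ for all $\varepsilon>0$.
\end{proposition}

\begin{proof}
Take $\tau>0$ with $N-2\rho-11\tau>\eta$, and put
\[ \mathcal{G}_\varepsilon=\Bigl\{\Phi\ \Big|\ \ocap(A_\varepsilon(\Phi))<\frac{\rho}{\rho+\tau}\Bigr\}. \]
Any neighborhood of $A_\varepsilon(\Phi)$ contains $A_\varepsilon(\Phi')$ for all $\Phi'$ close to $\Phi$. So $\mathcal{G}_\varepsilon$ is open by Lemma \ref{lem: averaging} (1).

Let $\Phi\in\bigcap_k\mathcal{G}_{1/k}$. The increasing union $\bigcup_kA_{1/k}(\Phi)$ consists of the points related to some other point, so it is invariant. Its measure is less than $1$ for every $\mu\in\M(X)$. Hence it is null for every ergodic measure, and thus for every invariant measure. By the Baire theorem, it remains to prove that $\mathcal{G}_\varepsilon$ is dense. We perturb a given $\Phi$ in three steps.

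\textbf{Step 1: a coarse quantization.}
Apply Lemma \ref{lem: cells} with $k=2N$ to get functions $e^0_1,\dots,e^0_{2N}$, and let $e^0$ be their sum. Perturb $\Phi$ to $(f_0,h_0)$ so that, for each $i\in[N]$:
\begin{itemize}
\item $f_0(\cdot,i)$ is constant on each cell of $e^0_i$, with values in a finite set $\Lambda_0$ disjoint from $\Lambda$;
\item $h_0(\cdot,i)$ is a nonzero constant on each cell of $e^0_{N+i}$.
\end{itemize}
Take a small $\Delta>0$ such that $\Lambda$, $\Lambda_0$ and $\Lambda_0+\Delta$ are pairwise disjoint. Take $\xi>0$ smaller than half the distances between these three sets, and smaller than the absolute values of the constants chosen for $h_0$. By Lemma \ref{lem: averaging} (2), there is $F_1$ with
\begin{equation}\label{eq: coarse bound}
\Av_{F_1}\Av_{F_0}e^0<\rho.
\end{equation}

\textbf{Step 2: a fine quantization.}
By Lemma \ref{lem: averaging} (2) and (4), there are an open cover $U_1,\dots,U_L$ of $X$ and a finite set $F_2$ with $\Av_{F_2}1_{U_l}\le\tau/N$ for all $l$. Take $F$ so invariant that every function $u:X\to[0,2N]$ satisfies
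\begin{align}
|\Av_Fu(tx)-\Av_Fu(x)|&<\frac{\tau}{2(L+1)}\qquad(x\in X,\ t\in F_0F_1\cup F_2),\label{eq: slow}\\
|\Av_F\Av_{F_0}u-\Av_F\Av_{F_2}u|&\le\tau.\label{eq: change of window}
\end{align}
The first condition uses right invariance, and the second uses left invariance.

Apply Lemma \ref{lem: cells} again to get $e_1,\dots,e_{2N}$, and let $e$ be their sum. We take the cells so small that each lies in some $U_l$, and that
\begin{equation}\label{eq: small cells}
\text{$gx$ and $gy$ lie in one cell for some $g\in F_0F$}\ \Longrightarrow\ d(x,y)<\varepsilon.
\end{equation}
If the cells are small enough, we can also perturb $f_0$ and $h_0$ by less than $\xi$, to $f_1$ and $h_1$, so that:
\begin{itemize}
\item $f_1(\cdot,i)$ is a constant $v_C$ on each cell $C$ of $e_i$, and all the numbers $v_C$ and $v_C+\Delta$ are distinct and lie outside $\Lambda$;
\item $h_1(\cdot,i)$ is a nonzero constant on each cell of $e_{N+i}$.
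\end{itemize}

\textbf{Step 3: a shift which reveals atypical points.}
Put
\[ \bar e=\Av_F\Av_{F_0}e,\qquad\theta=(L+1)\Bigl\langle\frac{\bar e-\rho-2\tau}{\tau}\Bigr\rangle. \]
Take a continuous function $\ell:X^{[N]}\to[1,L]$ such that, on each cell $C$ of $e_i$, the function $\ell(\cdot,i)$ equals an integer $l$ with $C\subset U_l$. Define
\[ f'(x,i)=f_1(x,i)+\Delta\,\bigl\langle\theta(x)-\ell(x,i)\bigr\rangle,\qquad\Phi'=(f',h_1). \]
The map $\Phi'$ is as close to $\Phi$ as we wish.

Let $S$ be the set of $x$ with $x\in U_{\lfloor\theta(x)\rfloor}$, where $U_0=U_{L+1}=\emptyset$. If $x\notin S$ lies in a cell $C$ of $e_i$, then $f'(x,i)\in\{v_C,v_C+\Delta\}$. By (\ref{eq: slow}), for each $x$ the integer $\lfloor\theta(tx)\rfloor$ takes at most two values as $t$ runs over $F_2$. So $\Av_{F_2}(N1_S)\le2\tau$, and (\ref{eq: change of window}) gives
\begin{equation}\label{eq: S small}
\Av_F\Av_{F_0}(N1_S)\le3\tau.
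\end{equation}

We claim that $A_\varepsilon(\Phi')\subset\{\bar e>\rho+\tau\}$. Since $\sup_\mu\int\bar e\,d\mu<\rho$, Markov's inequality then gives $\Phi'\in\mathcal{G}_\varepsilon$.

Suppose to the contrary that $(x,y)\in\Rel_0(\Phi')$, $d(x,y)\ge\varepsilon$ and $\bar e(x)\le\rho+\tau$. From now on $\sigma_0$ refers to $\Phi'$. By the definition of $\Rel_0$, we have $\Av_T\Av_{F_0}\sigma_0(x,y)\le\eta$ for every nonempty finite set $T$.

\textit{Case 1: $\bar e(y)\ge\rho+4\tau$.}
Let $g\in F_0F_1$. By (\ref{eq: slow}), we have $\theta(gx)=0$ and $\theta(gy)=L+1$. If $e^0_i(gx)<1$ and $e^0_i(gy)<1$, then $f'(gx,i)$ is within $\xi$ of $\Lambda_0$, and $f'(gy,i)$ is within $\xi$ of $\Lambda_0+\Delta$. So $i$ is counted in $\diff_0(gx,gy)$. Also $h_1(\cdot,i)\neq0$ wherever $e^0_{N+i}<1$. Hence
\[ \sigma_0(gx,gy)\ge N-e^0(gx)-e^0(gy). \]
By (\ref{eq: coarse bound}), we get $\Av_{F_1}\Av_{F_0}\sigma_0(x,y)>N-2\rho>\eta$. This is a contradiction.

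\textit{Case 2: $\bar e(y)<\rho+4\tau$.}
Let $g\in F_0F$. Suppose that $e_i(gx)<1$, $e_i(gy)<1$ and $gx,gy\notin S$. By (\ref{eq: small cells}), $gx$ and $gy$ lie in different cells of $e_i$, so $i$ is counted in $\diff_0(gx,gy)$. Also $h_1(\cdot,i)\neq0$ wherever $e_{N+i}<1$. Hence
\[ \sigma_0(gx,gy)\ge N-e(gx)-e(gy)-N1_S(gx)-N1_S(gy). \]
By (\ref{eq: S small}),
\[ \Av_F\Av_{F_0}\sigma_0(x,y)\ge N-(\rho+\tau)-(\rho+4\tau)-6\tau>\eta. \]
This is again a contradiction, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{thm: technical}}\label{sec: final}

In this section $X$ is aperiodic, has weak comparison with constant $C$, and satisfies $\dim(X,G)<N/2$. We identify maps $X\to\mathbb{R}^N$ with functions on $X^{[N]}$.

Call $I_f$ an \textbf{$\varepsilon$-embedding} if $I_f(x)=I_f(y)$ implies $d(x,y)<\varepsilon$. By compactness, this is an open condition on $f$. Maps into the open cube are dense in $C(X,[0,1]^N)$. So by the Baire theorem it is enough to prove the following.

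\begin{proposition}\label{prop: main}
Let $f_*\in C(X^{[N]},\mathbb{R})$ and $0<\zeta,\varepsilon<1$. There is a continuous function $\tilde f$ with $|\tilde f-f_*|<4\zeta$ such that $I_{\tilde f}$ is an $\varepsilon$-embedding.
\end{proposition}

\subsection{Setting of the proof}

The order of the following choices is important. Fix $\dim(X,G)<\rho<N/2$ and $\delta>0$ with $3\delta<N-2\rho$.

Take points $x_1,\dots,x_m$ whose open $\varepsilon/2$-balls cover $X$, and put $\varphi_k(x)=1+\langle d(x,x_k)\rangle\in[1,2]$. Then
\begin{equation}\label{eq: phi}
\varphi_k(x)=\varphi_k(y)\ \text{ for all }k\in[m]\ \Longrightarrow\ d(x,y)<\varepsilon.
\end{equation}

\textit{Switches and floors.}
Apply Lemma \ref{lem: switches} with $\varepsilon_0$ so small that $f_*$ oscillates by less than $\zeta$ on each $O_l$, and that $\ocap(\overline{O_l})<\delta$. We get sets $O_l$, sets $E_1,\dots,E_q$ and arrows $\gamma_1,\dots,\gamma_q$. Choose distinct numbers $\lambda_1,\dots,\lambda_q$, the \textit{floors}, with
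\[ f_*-3\zeta<\lambda_j<f_*-\zeta\quad\text{on }E_j. \]
Put $\Lambda=\{\lambda_1,\dots,\lambda_q\}$.

Take a compact syndetic set $K\subset\bigcup E_j$ with a compact neighborhood $K'\subset\bigcup E_j$. Choose $0<\varepsilon'<\varepsilon$ such that, for all $j$,
\begin{equation}\label{eq: margin}
(x,i)\in K'\cap E_j,\ \ d(x,y)<\varepsilon'\ \Longrightarrow\ (y,i)\in E_j.
\end{equation}

Let $\Gamma\subset G$ consist of the identity and the group parts of the arrows $\gamma_j^{-1}$. Take $F_0$ so invariant that
\begin{equation}\label{eq: F0}
|E_j|_{F_0,x}\le\delta|F_0|\quad(\forall j,\ \forall x),\qquad 2N\,|\Gamma F_0\setminus F_0|\le\delta|F_0|.
\end{equation}
Let $F_1$ be given by Lemma \ref{lem: marker} for the sets $E_1,\dots,E_q$, $K$ and $F_0$.

\textit{The base signal.}
Take a continuous function $h_*$ on $X^{[N]}$ which equals $2$ on $K$ and $-2$ outside $K'$. Apply Proposition \ref{prop: decoding} with $\Lambda$, $F_0$ and $\eta=3\delta$. We get $\Phi=(f,h)$ with $|f-f_*|<\zeta$, $|h-h_*|<1$ and $\ocap(A_{\varepsilon'}(\Phi))=0$. Note that
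\begin{equation}\label{eq: above floor}
f>\lambda_j\quad\text{on }E_j.
\end{equation}

Take a compact neighborhood $A\subset X$ of $A_{\varepsilon'}(\Phi)$ with
\begin{equation}\label{eq: A small}
(Cmq+N)\,\ocap(A)<\frac1{|F_1|}.
\end{equation}
Recall that the condition $(x,y)\in\Rel_w(\Phi)$ is closed in $(x,y,w)$. So for all small $w>0$,
\begin{equation}\label{eq: decoding}
(x,y)\in\Rel_w(\Phi),\ \ d(x,y)\ge\varepsilon'\ \Longrightarrow\ x\in A.
\end{equation}
We fix such a $w$, smaller than $\zeta$ and smaller than all differences between distinct floors.

\textit{The usable switches.}
The function $\varpi=\langle1+h/w\rangle$ equals $1$ on $K$ and is supported in $K'$. Lemma \ref{lem: marker} gives an $F_1$-syndetic open set $W\subset K'$ and a set $S$ with
\begin{equation}\label{eq: W}
W\subset\{|h|\le w\}\cup S,\qquad |S|_{F_0,x}\le\delta|F_0|\quad(\forall x).
\end{equation}
We use only the switches in $W'=W\setminus(A\times[N])$. Their registers form the open set
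\[ B=\bigcup_{j=1}^q\gamma_j(E_j\cap W'). \]
By (\ref{eq: A small}), every $\mu\in\M(X)$ satisfies
\[ \mu(B)\ge\frac{\mu(W')}{q}\ge\frac1q\Bigl(\frac1{|F_1|}-N\mu(A)\Bigr)>Cm\,\mu(A). \]
So weak comparison gives $A\times[m]\prec B$.

\subsection{Construction of the map $\tilde f$}

Take open sets $Q_\alpha$ covering $A\times[m]$, and arrows $\beta_\alpha$, such that the sets $B_\alpha=\beta_\alpha Q_\alpha$ are pairwise disjoint subsets of $B$. After subdividing, we may assume that each $B_\alpha$ lies in one $O_l$. So we can choose distinct numbers $c_\alpha$, the \textit{tags}, with $|c_\alpha-f_*|<\zeta$ on $B_\alpha$.

We need four kinds of continuous cutoff functions $X^{[N]}\to[0,1]$. Take compact sets $Q'_\alpha\subset Q_\alpha$ covering $A\times[m]$, and choose $a_\alpha$ and $t_\alpha$ with
\[ a_\alpha=1\text{ on }\beta_\alpha Q'_\alpha,\qquad t_\alpha=1\text{ on }\supp\,a_\alpha,\qquad\supp\,t_\alpha\subset B_\alpha. \]
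The set $P=\bigcup_\alpha\supp\,t_\alpha$ is a compact subset of $B$. So there is a compact set $P'\subset W'$ with $P\subset\bigcup_j\gamma_j(E_j\cap P')$. Choose $b'$ and $b$ with
\[ b'=1\text{ on }P',\qquad b=1\text{ on }\supp\,b',\qquad\supp\,b\subset W'. \]

Define the \textit{message} $\psi:X^{[N]}\to[0,2]$ by
\[ \psi(z)=a_\alpha(z)\,\varphi_k(x)\qquad\text{for }z=\beta_\alpha(x,k)\in B_\alpha, \]
and by $\psi=0$ elsewhere. Finally put
\[
\tilde f(u)=
\begin{cases}
(1-b(u))f(u)+b(u)\lambda_j-\dfrac w2\,b'(u)\,\psi(\gamma_ju) & (u\in E_j),\\[2mm]
(1-t_\alpha(u))f(u)+t_\alpha(u)\,c_\alpha & (u\in B_\alpha),\\[1mm]
f(u) & (\text{otherwise}).
\end{cases}
\]
The sets $E_j$ and $B_\alpha$ are pairwise disjoint by Lemma \ref{lem: switches} (2), and in each of them $f$ is modified only on a compact subset. So $\tilde f$ is continuous. It satisfies $|\tilde f-f_*|<4\zeta$.

In words, a switch first goes down to its floor, then its register is set to a tag, and only then does the switch go below the floor. We will use the following properties.

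\begin{itemize}
\item[(a)] If $u\notin P$ and $b(u)=0$, then $\tilde f(u)=f(u)$.
\item[(b)] Every point of $P$ has the form $\gamma_ju$, where $u\in E_j\cap W'$ and $b(u)=b'(u)=1$.
\item[(c)] If $u\in E_j$ and $b(u)=1$, then $\lambda_j-w\le\tilde f(u)\le\lambda_j$.
\item[(d)] If $u\in E_j$ and $\tilde f(u)<\lambda_j$, then $b(u)=1$, and for some $\alpha$ we have $\gamma_ju\in B_\alpha$ and $\tilde f(\gamma_ju)=c_\alpha$.
\end{itemize}

The first three are immediate. For (d), the inequality (\ref{eq: above floor}) forces $b'(u)\psi(\gamma_ju)>0$.

\subsection{The map $I_{\tilde f}$ is an $\varepsilon$-embedding}

We first check that the modification erases no more than the base signal can tolerate. One switch can destroy two coordinates, its own and its register's. But it destroys the second only when it is at its floor, and this is visible in the output.

\begin{lemma}\label{lem: charging}
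If $I_{\tilde f}(x)=I_{\tilde f}(y)$, then $(x,y)\in\Rel_w(\Phi)$.
\end{lemma}

\begin{proof}
We may assume $x\neq y$. For a coordinate $c=(g,i)\in G\times[N]$ and $z\in\{x,y\}$, write $c_z=(gz,i)$. An arrow $(s,i,j)$ acts on coordinates by $(g,i)\mapsto(sg,j)$.

Call $c$ a \textit{discrepancy} if $i$ is counted in $\diff_w(gx,gy)$. We charge each discrepancy $c$ to a pair $(c',z)$ with $b(c'_z)>0$, in such a way that no pair is charged twice.

Suppose first that $c_x\in P$ or $c_y\in P$. Choose one $z$ with $c_z\in P$. By (b), there is $j$ such that $c'=\gamma_j^{-1}c$ satisfies $c'_z\in E_j$ and $b(c'_z)=1$. We charge $c$ to $(c',z)$. The pair $(c',z)$ determines $j$, and hence it determines $c$. So these charges go to distinct pairs.

Suppose next that $c_x\notin P$ and $c_y\notin P$. We claim that, for some $z\in\{x,y\}$, we have $b(c_z)>0$ and the pair $(c,z)$ was not charged in the first step. Then we charge $c$ to that pair.

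To prove the claim, note that $f(c_x)\neq f(c_y)$ and $\tilde f(c_x)=\tilde f(c_y)$. By (a) and symmetry, we may assume $b(c_x)>0$. If $(c,x)$ was not charged, we are done. Otherwise $b(c_x)=1$ and $c_x\in E_j$ for some $j$. By (c), the number $\tilde f(c_y)=\tilde f(c_x)$ lies within $w$ of $\lambda_j$. Since $f(c_y)$ does not, (a) gives $b(c_y)>0$.

If $(c,y)$ had been charged as well, then $b(c_y)=1$ and $c_y\in E_{j'}$ for some $j'$. By (c) and the choice of $w$, we would have $j'=j$. Then both charges would come from the single coordinate $\gamma_jc$, which is impossible. This proves the claim.

A discrepancy in $F_0g\times[N]$ is charged to a coordinate in $\Gamma F_0g\times[N]$. Since $\supp\,b\subset W$, we get from (\ref{eq: F0}) and (\ref{eq: W}) that
\begin{align*}
\sum_{s\in F_0}\diff_w(sgx,sgy)&\le|W|_{\Gamma F_0,\,gx}+|W|_{\Gamma F_0,\,gy}\\
&\le\sum_{s\in F_0}\bigl(\wall_w(sgx)+\wall_w(sgy)\bigr)+3\delta|F_0|.
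\end{align*}
This holds for every $g\in G$, so $(x,y)\in\Rel_w(\Phi)$.
\end{proof}

Now suppose that $I_{\tilde f}(x)=I_{\tilde f}(y)$ and $d(x,y)\ge\varepsilon$. By Lemma \ref{lem: charging} and (\ref{eq: decoding}), both $x$ and $y$ belong to $A$.

Fix $k\in[m]$, and take $\alpha$ with $(x,k)\in Q'_\alpha$. Put $z_x=\beta_\alpha(x,k)$ and $z_y=\beta_\alpha(y,k)$. Then
\[ \tilde f(z_x)=c_\alpha,\qquad\psi(z_x)=\varphi_k(x). \]
By (b), there is $j$ such that $u_x=\gamma_j^{-1}z_x$ lies in $E_j\cap W'$ and satisfies $b(u_x)=b'(u_x)=1$. Put $u_y=\gamma_j^{-1}z_y$. Then $u_x=(gx,i)$ and $u_y=(gy,i)$ for some $g\in G$ and $i\in[N]$.

Since $u_x\in W'$, we have $gx\notin A$. The pair $(gx,gy)$ belongs to $\Rel_w(\Phi)$, so (\ref{eq: decoding}) gives $d(gx,gy)<\varepsilon'$. By (\ref{eq: margin}), $u_y\in E_j$. Moreover
\[ \tilde f(u_y)=\tilde f(u_x)=\lambda_j-\frac w2\,\varphi_k(x)<\lambda_j. \]
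By (d), we have $b(u_y)=1$, and $z_y\in B_{\alpha'}$ with $\tilde f(z_y)=c_{\alpha'}$ for some $\alpha'$. The equation $\tilde f(z_y)=\tilde f(z_x)$ gives $\alpha'=\alpha$. Comparing the values of $\tilde f$ at $u_x$ and $u_y$, we obtain
\[ \varphi_k(x)=b'(u_y)\,a_\alpha(z_y)\,\varphi_k(y)\le\varphi_k(y). \]

Exchanging the roles of $x$ and $y$ gives the reverse inequality. So $\varphi_k(x)=\varphi_k(y)$ for all $k$, and (\ref{eq: phi}) gives $d(x,y)<\varepsilon$. This contradiction proves Proposition \ref{prop: main}. Theorems \ref{thm: technical} and \ref{thm: main} follow.

\end{document}
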